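\documentclass[12pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,esint,fullpage}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\loc}{\mathrm{loc}}
\renewcommand{\d}{\,\mathrm{d}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\renewcommand{\div}{\operatorname{div}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Normalized $p(x,t)$-Laplace systems with measurable exponent]{Gradient regularity for parabolic normalized $p(x,t)$-Laplace equations and systems with measurable exponent}
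\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary: 35B65, 35K40; Secondary: 35K92, 35K55, 35D40.}
\keywords{normalized $p$-Laplacian, measurable exponent, non-divergence parabolic systems, Uhlenbeck structure, viscosity solutions}

\begin{abstract}
We prove interior H\"older estimates for the spatial gradient of solutions to $u_t=|Du|^\gamma\Delta^N_{p(x,t)}u+f$, where $\gamma>-1$, $f$ is bounded, and $p$ is an arbitrary measurable function with values in a compact subinterval of $(1,\infty)$. The estimates hold in every dimension, for strong solutions of the system and for viscosity solutions of the scalar equation. They also give $C^{2,\alpha}$-regularity for a class of fully nonlinear parabolic equations that are neither convex nor concave.

\medskip
\noindent\textsc{R\'esum\'e.} Nous d\'emontrons la continuit\'e h\"old\'erienne du gradient pour les \'equations et les syst\`emes paraboliques associ\'es au $p(x,t)$-laplacien normalis\'e, lorsque l'exposant est seulement mesurable, \`a valeurs dans un compact de $(1,\infty)$.
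\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the interior regularity of solutions to the parabolic normalized $p(x,t)$-Laplace system
\begin{equation}\label{model}
u_t=|Du|^\gamma\Delta^N_{p(x,t)}u+f,\qquad \Delta^N_pu:=\Delta u+(p-2)\frac{Du}{|Du|}D|Du|,
\end{equation}
in $\Omega_T=\Omega\times(0,T)$. Here $\Omega\subset\R^n$ is open, $u$ takes values in $\R^N$ with $N\ge1$, $Du$ is the spatial gradient, $\gamma>-1$, and $f$ is bounded. We show that $Du$ is locally H\"older continuous under the sole condition
\begin{equation}\label{pbound}
p \text{ is measurable},\qquad 1<p_-\le p(x,t)\le p_+<\infty .
\end{equation}

When $p$ is constant and $\gamma=p-2$, \eqref{model} is the parabolic $p$-Laplace system. Its gradient regularity is due to Ural'tseva \cite{Ura} and Uhlenbeck \cite{Uhl} in the stationary degenerate case, and to DiBenedetto and Friedman \cite{DF} in the time dependent case. For other values of $\gamma$ the divergence structure is lost. In the scalar case with constant $p$, gradient H\"older estimates were proved by Jin and Silvestre \cite{JS} for $\gamma=0$ and by Imbert, Jin and Silvestre \cite{IJS} for $\gamma>-1$; see \cite{AP} for bounded source terms and \cite{Gar} for a recent anisotropic version. These proofs differentiate the equation and use the Krylov--Safonov theory, which is not available for systems. Hupp and Mi\'skiewicz \cite[Section 2.2]{HM} pointed out that for $N>1$ and $\gamma=0$ the step from a bounded to a H\"older continuous gradient was missing, even for constant $p$.

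Variable exponents arise from tug-of-war games with varying probabilities \cite{AHP,PR}. For $N=1$, $\gamma=0$ and $f=0$, Fang and Zhang \cite{FZ} obtained the H\"older continuity of $Du$ when $p\in C^1$. Siltakoski \cite{Sil} treated the inhomogeneous elliptic equation with Lipschitz $p$, and Lipschitz estimates for the corresponding games with H\"older continuous $p$ were proved in \cite{ALPR}. In these works the constants depend on the regularity of $p$.

Under \eqref{pbound} alone, the scalar equation with $\gamma=0$ is uniformly parabolic with measurable coefficients. Its solutions are therefore H\"older continuous \cite{KS}, but for $n\ge3$ uniform ellipticity gives nothing more \cite{Saf}. The comparison with the divergence form is not encouraging either. An exponent that is measurable in time only can be allowed there \cite{AGT}, but the one-dimensional solutions $u'=2^{1/(p(x)-1)}$ show that a jump of $p$ in space makes the gradient jump.

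We prove that for \eqref{model} no regularity of $p$ is needed, in space or in time, and that this remains true for systems.

\subsection{Setting of the problem and main results}

We consider the more general system
\begin{equation}\label{system}
u_t=|Du|^\gamma\big(\Delta u+\bB(x,t)\,D|Du|\big)+f\quad\text{in }\Omega_T ,
\end{equation}
where $f\in L^\infty(\Omega_T,\R^N)$. A \emph{strong solution} is a continuous map $u$ with $Du\in L^\infty_\loc$ and $u_t,D^2u\in L^2_\loc$ which satisfies \eqref{system} almost everywhere. On the set $\{Du=0\}$, where $D^2u=0$ almost everywhere, \eqref{system} is read as $u_t=f$.

\begin{assumption}\label{ass}
The map $\bB:\Omega_T\to\R^{N\times n}$ is measurable, and there is $L\ge1$ such that, almost everywhere in $\{Du\ne0\}$,
\[
|\bB|\le L\qquad\text{and}\qquad |\xi|^2+\frac{(Du\,\xi)\cdot(\bB\xi)}{|Du|}\ge\frac{|\xi|^2}{L}\quad\text{for all }\xi\in\R^n .
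\]
\end{assumption}

The model \eqref{model}--\eqref{pbound} corresponds to $\bB=(p-2)Du/|Du|$, with $L$ depending only on $p_\pm$. The regularized system
\begin{equation}\label{regularized}
u_t=v_\mu^\gamma\Big(\Delta u+(p(x,t)-2)\frac{Du}{v_\mu}Dv_\mu\Big)+f,\qquad v_\mu:=\sqrt{\mu^2+|Du|^2},
\end{equation}
is also included, with $L$ independent of $\mu>0$. Indeed, the map $(u,\mu x_1)$ solves \eqref{system}, where $\bB$ is the matrix $(p-2)Du/v_\mu$ with a zero row appended.

\begin{theorem}\label{thm:main}
Let $\gamma>-1$, and let $u$ be a strong solution to \eqref{system} under Assumption~\ref{ass}. Then $Du$ is locally H\"older continuous. There are $\alpha\in(0,1)$ and $c>0$ depending only on $n,N,L,\gamma$, and $d=d(\gamma)\ge1$, such that for all $Q_{2R}=Q_{2R}(z_0)\Subset\Omega_T$,
\begin{equation}\label{mainest}
\sup_{Q_R}|Du|+R^\alpha[Du]_{\alpha;Q_R}\le c\Big(1+\frac1R\osc_{Q_{2R}}u+R\|f\|_{L^\infty(Q_{2R})}\Big)^{d}.
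\end{equation}
\end{theorem}

For scalar equations no differentiability has to be assumed. Enlarging the interval, we always take $p_-\le2\le p_+$. For $\xi\ne0$ and a symmetric matrix $X$, let $\cM^+(\xi,X)$ and $\cM^-(\xi,X)$ be the maximum and the minimum of
\[
|\xi|^\gamma\Big(\tr X+(p-2)\frac{X\xi\cdot\xi}{|\xi|^2}\Big)\qquad\text{over }p\in[p_-,p_+].
\]
Fix an even integer $q>2$ with $(q-1)(1+\gamma)>1$. Given $F\ge0$, we say that $u\in C(\Omega_T)$ belongs to $\cS(F)$ if both $u$ and $-u$ have the following property. Whenever $\varphi$ is smooth and touches the function from above at $(x_0,t_0)$, then at this point
\begin{itemize}
\item[(a)] $\varphi_t\le\cM^+(D\varphi,D^2\varphi)+F$, if $D\varphi\neq0$;
\item[(b)] $\varphi_t\le F$, if $\varphi(x,t)=A|x-x_0|^q+b(t)$ with $A>0$.
\end{itemize}
Every viscosity solution of \eqref{model}--\eqref{pbound} with $N=1$ and $|f|\le F$ lies in $\cS(F)$. For $\gamma<0$ we refer here to the definition of \cite{OS}. The class does not depend on how the discontinuities of $p$ are treated.

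\begin{theorem}\label{thm:visc}
Let $\gamma>-1$ and $u\in\cS(F)$. Then $Du$ exists, is locally H\"older continuous, and satisfies \eqref{mainest} with $F$ in place of $\|f\|_{L^\infty}$. The constants depend only on $n,p_-,p_+,\gamma$.
\end{theorem}

We record two consequences. The first one shows that strong solutions exist for every measurable exponent.

\begin{corollary}\label{cor:exist}
Let $\gamma>-1$ and $\mu>0$, let $p$ satisfy \eqref{pbound} on $\mathbb T^n\times(0,\infty)$, where $\mathbb T^n$ is a flat torus, and let $u_0:\mathbb T^n\to\R^N$ be Lipschitz. Then \eqref{regularized} with $f=0$ has a global strong solution with initial value $u_0$.
\end{corollary}

The second one follows by applying Theorem~\ref{thm:main} to a gradient. For smooth elliptic equations of a related form, a priori estimates were obtained by Caffarelli and Yuan \cite{CY}.

\begin{corollary}\label{cor:fully}
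Let $H:[0,\infty)\to\R$ have Lipschitz constant $k<1$, with $H(0)=0$, and let $u$ be a viscosity solution to $u_t=\Delta u+H(|D^2u|)$ in $\Omega_T$. Then $u$ is a classical solution, and for $Q_{2R}\Subset\Omega_T$,
\[
R^2\sup_{Q_R}|D^2u|+R^{2+\alpha}[D^2u]_{\alpha;Q_R}\le c\osc_{Q_{2R}}u ,
\]
where $\alpha\in(0,1)$ and $c$ depend only on $n$ and $k$.
\end{corollary}

We do not address uniqueness, and our results do not allow an additional measurable factor in front of $u_t$, as in the normalization of \cite{PR}.

Let us describe the proof. Although \eqref{system} cannot be differentiated, a high power of $|Du|$ satisfies a divergence form identity in which no derivative of $\bB$ occurs (Lemma~\ref{lem:identity}). We then use the alternative of DiBenedetto and Friedman \cite{DF}, with one family of intrinsic cylinders for the degenerate and the singular range, as in \cite{Lie,OSS}. In the nondegenerate case the De Giorgi--Nash theorem controls $D|Du|$, which is then treated as a source term in the heat equation. Ok \cite{Ok} used such a triangular structure to remove the continuity of $a'$ from the theory of the autonomous elliptic system $\div(a(|Du|)Du)=0$.

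The main difficulty is that \eqref{system} has no monotone vector field and no comparison principle. Thus there is no immediate Caccioppoli inequality for $Du$ minus a constant matrix, and no evident bound for $u_t$ where $|Du|$ is small. We first prove a modulus of continuity in time by a dead core argument (Lemma~\ref{lem:time}). We then obtain a Caccioppoli inequality from the fact that the linear part of the flux is divergence free (Lemma~\ref{lem:cacc}). The quantitative gradient bound follows from the H\"older estimate by interpolation. Finally, we approximate every function in $\cS(F)$ by smooth solutions of \eqref{regularized}, with exponents chosen so as to push the approximation towards the given function.

\section{Preliminaries}

\subsection{Notation and scaling}

We write $z=(x,t)$ and
\[
Q^\lambda_r(z_0):=B_r(x_0)\times(t_0-\lambda^{-\gamma}r^2,t_0),\qquad Q_r(z_0):=Q^1_r(z_0).
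\]
The vertex is the origin unless it is specified. The seminorm $[\,\cdot\,]_{\alpha;Q}$ refers to the distance $|x-x'|+|t-t'|^{1/2}$, and $(h)_r$ is the mean of $h$ over $Q_r$. Suprema and oscillations are essential ones. Matrices carry the Euclidean norm, $P_i\in\R^N$ is the $i$-th column of $P\in\R^{N\times n}$, and $u_i=\partial_{x_i}u$. Repeated indices are summed. In Sections~\ref{sec:id}--\ref{sec:lip}, constants depend only on $n,N,L,\gamma$ unless a further dependence is indicated.

If $u$ solves \eqref{system}, then
\begin{equation}\label{scaling}
\tilde u(x,t):=\frac{u(x_0+rx,\,t_0+\lambda^{-\gamma}r^2t)}{\lambda r}
\end{equation}
solves a system of the same form with the same $L$. The gradient is divided by $\lambda$, the source is multiplied by $r\lambda^{-1-\gamma}$, and $Q^\lambda_r(z_0)$ becomes $Q_1$.

Test functions need not vanish at the top of a cylinder $Q$. If $h\ge0$ is bounded and $h_t+g=\div X$ with $g,X\in L^1(Q)$, then cutting off near the top gives
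\begin{equation}\label{test}
\int_Qg\zeta\d z\le\int_Q(h\zeta_t-X\cdot D\zeta)\d z
\end{equation}
for every $0\le\zeta\in C^1(\overline Q)$ vanishing near the parabolic boundary.

\subsection{Linear equations with measurable coefficients}

In this subsection $\bA$ and $\bA_j$ are measurable $n\times n$ matrices, not necessarily symmetric, with $|\bA|\le L_0$ and $\bA\xi\cdot\xi\ge|\xi|^2/L_0$. Constants depend on $n$ and $L_0$. We recall the De Giorgi--Nash--Moser estimates; see \cite{Mos,Tru} and \cite[Chapter III]{LSU}.

\begin{lemma}\label{lem:DGNM}
Let $h\in C_tL^2_x\cap L^2_tW^{1,2}_x$, let $k\ge0$, and let $b$ be a vector field with $|b|\le k$.
\begin{itemize}
\item[(i)] If $h\ge0$ and $h_t-\div(\bA Dh+b)\le k$ in $Q_\varrho$, $\varrho\le1$, then
\[
\sup_{Q_{\varrho/2}}h\le c\Big(\fint_{Q_\varrho}h^2\d z\Big)^{1/2}+ck\varrho .
\]
\item[(ii)] If $h\ge0$ and $h_t-\div(\bA Dh+b)\ge-k$ in $Q_1$, then for $\rho\in(0,\frac14)$,
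\[
\int_{B_{1-\rho}\times(-1+\rho,-\rho)}h\d z\le c_\rho\Big(\inf_{Q_\rho}h+k\Big).
\]
\item[(iii)] There is $\alpha_0\in(0,1)$ such that, if $h_t=\div(\bA Dh)$ in $Q_{3/4}$, then
\[
\int_{Q_\rho}|Dh|^2\d z\le c\rho^{n+2\alpha_0}\|h\|^2_{L^1(Q_{3/4})}\qquad\text{for }\rho\le\tfrac12 .
\]
\end{itemize}
\end{lemma}

Part (iii) is stable under perturbations that are small in $L^1$.

\begin{lemma}\label{lem:split}
Let $M\ge1$, $\|h_j\|_{L^2(Q_1)}\le M$ and $Dh_j\in L^2(Q_1)$. Suppose that
\[
\partial_th_j-\div(\bA_jDh_j+b_j)=g_j\quad\text{in }Q_1,
\]
where $b_j\to0$ in $L^2(Q_1)$ and $g_j\to0$ in $L^1(Q_1)$. Then there are vector fields $Y_j$ such that $Dh_j-Y_j\to0$ in $L^1(Q_{1/2})$ and, for large $j$,
\[
\int_{Q_\rho}|Y_j|^2\d z\le cM^2\rho^{n+2\alpha_0}\qquad\text{for all }\rho\le\tfrac12 .
\]
\end{lemma}

\begin{proof}
Mollify the equation, averaging over earlier times only. Choose the scale so small that $Dh_j$ and $\bA_jDh_j$ change by at most $1/j$ in $L^2(Q_{3/4})$, and include the commutator in $b_j$. Thus we may assume that $h_j$ and $g_j$ are smooth on $\overline{Q_{3/4}}$.

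Let $k_j$ be the energy solution of the same equation in $Q_{3/4}$ with zero parabolic boundary values. Given $\varphi_0$ and $\varphi$ with $|\varphi_0|,|\varphi|\le1$, solve
\[
-\zeta_t-\div(\bA_j^TD\zeta)=\varphi_0-\div\varphi
\]
with zero lateral and final values. By the energy estimate and \cite[Chapter III, Theorem 7.1]{LSU}, $\|\zeta\|_{L^\infty}+\|D\zeta\|_{L^2}\le c$. Since
\[
\int(k_j\varphi_0+Dk_j\cdot\varphi)\d z=\int(g_j\zeta-b_j\cdot D\zeta)\d z,
\]
both $k_j$ and $Dk_j$ tend to zero in $L^1(Q_{3/4})$. Take $Y_j:=D(h_j-k_j)$ and apply Lemma~\ref{lem:DGNM}(iii).
\end{proof}

\begin{lemma}\label{lem:heat}
Let $a\in[1/L_0,L_0]$ and let $W,DW\in L^2(Q_{1/2})$ satisfy $W_t-a\Delta W=\div\Gamma$. Suppose that $\int_{Q_{1/2}}|W|^2\d z\le M$ and $\int_{Q_\rho}|\Gamma|^2\d z\le M\rho^{n+2\alpha_0}$ for all $\rho\le\frac12$. Then
\[
\fint_{Q_\rho}|W-(W)_\rho|^2\d z\le cM\rho^{2\alpha_0}\qquad\text{for all }\rho\le\tfrac12 .
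\]
\end{lemma}

\begin{proof}
Compare $W$ in $Q_r$ with the solution of the homogeneous equation having the same parabolic boundary values. For $\rho\le r\le\frac12$ this gives
\[
\int_{Q_\rho}|W-(W)_\rho|^2\d z\le c\Big(\frac\rho r\Big)^{n+4}\int_{Q_r}|W-(W)_r|^2\d z+cr^2\int_{Q_r}|\Gamma|^2\d z .
\]
As $\alpha_0<1$, Campanato's iteration lemma \cite[Lemma 7.3]{Giu} concludes the proof.
\end{proof}

We also use the following case of Simon's compactness theorem \cite[Corollary 4]{Sim}.

\begin{lemma}\label{lem:simon}
Let $W_j$ and $DW_j$ be bounded in $L^2(Q_r)$, and let $\partial_tW_j=\div X_j+g_j$ with $X_j$ and $g_j$ bounded in $L^1(Q_r)$. Then $(W_j)$ is relatively compact in $L^2(Q_r)$.
\end{lemma}

\subsection{Classical solvability}\label{sec:classical}

Two known facts are needed in Section~\ref{sec:approx}.

\begin{itemize}
\item[(E)] A smooth equation $u_t=\mathcal F(x,t,u,Du,D^2u)$ on a flat torus, with $\partial\mathcal F/\partial(D^2u)$ positive definite, has a smooth local solution for smooth initial data. The solution can be continued as long as $u(\cdot,t)$ stays bounded in some $C^{2,\beta}$, $\beta>0$. The same holds, with $C^{1,\beta}$ in place of $C^{2,\beta}$, for smooth quasilinear systems satisfying the Legendre condition. See \cite[Chapter 8]{Lun} and \cite[Chapter 15]{Tay}.
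\item[(K)] Let $\mathcal F(z,X)$ be uniformly elliptic and, for each $z$, either convex or concave in $X$. Assume that $\mathcal F(z,X)/(1+|X|)$ is bounded and H\"older continuous in $z$, uniformly in $X$. Then bounded solutions of $u_t=\mathcal F(z,D^2u)$ in $Q_1$ satisfy a $C^{2,\beta}$-estimate in $Q_{1/2}$ for some $\beta>0$. This combines Krylov's theorem \cite{Kry} for the frozen equations with Wang's pointwise perturbation theorem \cite{Wan}.
\end{itemize}

\section{Differential identities for $|Du|$}\label{sec:id}

Let $u$ be a strong solution of \eqref{system} under Assumption~\ref{ass}, with $|f|\le F$. We write
\[
v:=|Du|,\qquad\Theta:=\frac{Du}{|Du|},
\]
with $\Theta=0$ where $v=0$. For
\[
m\ge m_0:=4+L|\gamma|+nL(L+|\gamma|)^2
\]
we set
\[
s:=m-2+\gamma,\qquad w:=\frac{v^m}{m},\qquad G:=v^sDu,\qquad S:=v^{s/2}|D^2u| .
\]
Note that $s\ge2$ and $m-2-\gamma\ge0$.

\begin{lemma}\label{lem:identity}
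There is $\cD\in L^1_\loc$ such that, in the sense of distributions,
\begin{equation}\label{id}
w_t+\cD=\div J,
\end{equation}
where
\begin{equation}\label{flux1}
J_i=\partial_kG_i\cdot u_k-u_i\cdot\partial_kG_k+v^{m-2}u_i\cdot u_t .
\end{equation}
Moreover,
\begin{equation}\label{flux2}
J=v^{s+1}(I+\Theta^T\bB)Dv+v^{m-1}\Theta^Tf ,
\end{equation}
and almost everywhere in $\{v\le1\}$,
\begin{equation}\label{diss}
\tfrac12S^2-cF^2\le\cD\le c(S^2+F^2),\qquad |J|+|DG|+v^{m-2}|u_t|\le c(S+F),
\end{equation}
with $c$ depending also on $m$. If $f=0$, then $\cD\ge\frac12S^2$ almost everywhere.
\end{lemma}

\begin{proof}
For $\Psi\in C^2(\R^{N\times n})$ and $\Lambda:=D\Psi(Du)$ we have
\begin{equation}\label{chain}
\partial_t\Psi(Du)=\partial_i(\Lambda_i\cdot u_t)-u_t\cdot\partial_i\Lambda_i .
\end{equation}
We also have
\begin{equation}\label{null}
\partial_i(G_k\cdot u_{ik}-G_i\cdot\Delta u)=\partial_iG_k\cdot u_{ik}-\partial_iG_i\cdot\Delta u .
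\end{equation}
Both identities are immediate for smooth maps. They extend to strong solutions by mollification, since $Du$ is locally bounded and $u_t,D^2u\in L^2_\loc$.

Since $\partial_kG_i=v^s(u_{ik}+sv_k\Theta_i)$ and $\Theta_i\cdot u_k=u_i\cdot\Theta_k$,
\[
\partial_kG_i\cdot u_k-u_i\cdot\partial_kG_k=G_k\cdot u_{ik}-G_i\cdot\Delta u=v^{s+1}v_i-v^su_i\cdot\Delta u .
\]
Inserting \eqref{system} into \eqref{flux1}, the terms with $\Delta u$ cancel and we get \eqref{flux2}. Adding \eqref{null} to \eqref{chain} with $\Psi(P)=|P|^m/m$, we get \eqref{id} with
\[
\cD=\partial_iG_k\cdot u_{ik}-\partial_iG_i\cdot\Delta u+u_t\cdot\partial_i(v^{m-2}u_i).
\]
Now
\[
\partial_iG_k\cdot u_{ik}=v^s(|D^2u|^2+s|Dv|^2),\qquad \partial_i(v^\beta u_i)=v^\beta(\Delta u+\beta\Theta Dv)\quad(\beta>0).
\]
Using \eqref{system} again, we find
\[
\begin{aligned}
\cD={}&v^s\Big[|D^2u|^2+(m-2)\big(|Dv|^2+\Theta Dv\cdot\bB Dv\big)+\gamma|Dv|^2+\Delta u\cdot(\bB-\gamma\Theta)Dv\Big]\\
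&+v^{m-2}f\cdot\big(\Delta u+(m-2)\Theta Dv\big).
\end{aligned}
\]
The last term in the square bracket is at most $\frac14|D^2u|^2+n(L+|\gamma|)^2|Dv|^2$ in absolute value. By Assumption~\ref{ass} and the choice of $m_0$, the bracket is therefore at least $\frac34|D^2u|^2$. Since $|Dv|\le|D^2u|$, the term containing $f$ is bounded by $\frac14S^2+cv^{m-2-\gamma}F^2$. This proves the lower bounds for $\cD$. The upper bounds can be read from the formulas above and from \eqref{system}.
\end{proof}

From now on $m=m_0$, except in the proof of Corollary~\ref{cor:exist}. The matrix
\[
\bA:=\begin{cases}v^\gamma(I+\Theta^T\bB)&\text{if }\frac18<v\le1,\\ I&\text{otherwise,}\end{cases}
\]
is bounded and uniformly elliptic, with constants depending only on $n,L,\gamma$.

Let $\psi\in C^2([0,\infty))$ vanish on $[0,\frac18]$, and write $\psi(v)=\Phi(w)$ with $\Phi\in C^2$. Mollifying \eqref{id}, multiplying by $\Phi'$ of the mollified function, and passing to the limit, we obtain
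\begin{equation}\label{psieq}
\partial_t\psi(v)=\div\big(\Phi'(w)J\big)+g_\psi,\qquad g_\psi:=-\Phi'(w)\cD-\Phi''(w)J\cdot Dw .
\end{equation}
By Lemma~\ref{lem:identity}, almost everywhere in $\{v\le1\}$,
\begin{equation}\label{psiest}
\Phi'(w)J=\bA D\psi(v)+\psi'(v)\Theta^Tf,\qquad|g_\psi|\le c_\psi(S^2+F^2).
\end{equation}

Two choices of $\psi$ will be used repeatedly. The first one is
\[
\psi_0(v):=\Phi_0(w),\qquad\Phi_0(w):=c_0\big(w-8^{-m}/m\big)_+^3,
\]
with $c_0$ chosen so that $\psi_0(1)=1$. Here $\Phi_0',\Phi_0''\ge0$, and \eqref{flux2} gives $J\cdot Dw\ge-cF^2$ where $\frac18<v\le1$. Hence
\begin{equation}\label{sub}
g_{\psi_0}\le-\tfrac12\Phi_0'(w)S^2+cF^2\qquad\text{in }\{v\le1\}.
\end{equation}

The second one is a fixed smooth function $\chi:[0,\infty)\to[0,1]$ with $\chi=0$ on $[0,\frac18]$ and $\chi=1$ on $[\frac14,\infty)$. We abbreviate $\chi(v)$ to $\chi$ and put $V:=\chi Du$. By \eqref{psieq}, and by \eqref{chain} applied to the entries of $V$,
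\begin{equation}\label{chieq}
\chi_t=\div X+g,\qquad V_t=\div X'+g' .
\end{equation}
Here $X=0$ in $\{v\ge\frac14\}$, and in $\{v\le1\}$ we have
\begin{equation}\label{chiest}
|X|+|X'|+|DV|+\chi|u_t|\le c(S+F),\qquad|g|+|g'|\le c(S^2+F^2).
\end{equation}
By mollification, the identities \eqref{psieq} and \eqref{chieq} may be multiplied by any bounded function with $W^{1,2}$-regularity in $(x,t)$.

\section{Continuity in time}

For scalar equations, a gradient bound gives a modulus of continuity in time by comparison with barriers. The next lemma replaces this argument. It shows that a fast motion of $u$ acts as an absorption term for $|Du|$ and forces the gradient to vanish.

\begin{lemma}\label{lem:time}
There is $K>1$ with the following property. Let $u$ be a strong solution near the closure of $B_2\times(t_1,t_2)$, with $|Du|\le1$ and $|f|\le1$ in this cylinder. Then
\[
|u(x,t_2)-u(x,t_1)|\le2+K(t_2-t_1)\qquad\text{for all }x\in B_1 .
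\]
\end{lemma}

\begin{proof}
\textit{Step 1. (Absorption)} Let $u$ be a strong solution near the closure of $B_1\times(t_*,0)$, with $|f|\le1$ in this cylinder. Let $e\in\R^N$ be a unit vector and let $y=e\cdot u-Kt+\text{const}$. Suppose that
\begin{equation}\label{record}
y(0,t)\le0\ \text{ for }t\in[t_*,0],\qquad y(\cdot,t_*)\le-1\ \text{ in }B_1,\qquad v\le1\ \text{ in }\{y>-1\}.
\end{equation}
Put $r_0:=2^{-1-\gamma}$, which is less than $1$ because $\gamma>-1$. We claim that, if $K$ is large enough independently of $t_*$, then
\begin{equation}\label{half}
v\le\tfrac12\quad\text{in }\{y>-\tfrac12\}\cap\big(B_{r_0}\times(t_*,0)\big).
\end{equation}

By \eqref{record}, the function $\phi:=(1+y)_+$ is $1$-Lipschitz in $x$ and is at most $1$ at $x=0$. Hence $\phi\le2$. Set $h:=\psi_0(v)\phi^2$, so that $0\le h\le4$. By \eqref{psieq} and \eqref{psiest},
\[
h_t-\div(\bA Dh+b)=\phi^2g_{\psi_0}-2\phi\,\Phi_0'(w)J\cdot Dy+2\phi\,\psi_0(v)(e\cdot u_t-K),
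\]
where $b:=\phi^2\psi_0'(v)\Theta^Tf-2\phi\,\psi_0(v)\bA Dy$ satisfies $|b|\le c$. The right-hand side vanishes outside $\{\frac18<v\le1\}$. In that set $|J|+|u_t|\le c(S+1)$ and $\psi_0(v)\le c\,\Phi_0'(w)$. Using \eqref{sub} and $2\phi\ge\phi^2$, we obtain
\begin{equation}\label{absorb}
h_t-\div(\bA Dh+b)+Kh\le\Phi_0'(w)\big(-\tfrac12\phi^2S^2+c\,\phi S\big)+c\le c .
\end{equation}
As $t\downarrow t_*$, $h$ tends to zero uniformly. Hence \eqref{absorb} holds in $B_1\times(-\infty,0)$ once we set $h=0$, $b=0$ and $\bA=I$ for $t\le t_*$.

Let $r_1:=(1+r_0)/2$. Testing \eqref{absorb} with $h$ times the square of a cut-off function gives
\[
K\int_{B_{r_1}\times(t-1,t)}h^2\d z\le c\qquad\text{for every }t\le0 .
\]
Thus Lemma~\ref{lem:DGNM}(i) yields, for every $\varrho<r_1-r_0$,
\[
h\le c\big(\varrho^{-(n+2)/2}K^{-1/2}+\varrho\big)\quad\text{in }B_{r_0}\times(-\infty,0).
\]
Choose first $\varrho$ small and then $K>1$ large, so that the right-hand side is at most $\frac14\psi_0(\frac12)$. This proves \eqref{half}.

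\smallskip
\textit{Step 2. (Iteration)} Assume in addition that $y(0,0)=0$. Apply \eqref{scaling} with $\lambda=\frac12$ and $r=r_0$, that is,
\[
\tilde u(x,t)=2^{2+\gamma}u(r_0x,2^{-2-\gamma}t),
\]
and transform $y$ in the same way. This changes neither $K$ nor the bound for $f$. By \eqref{half}, the new functions satisfy \eqref{record} with initial time $2^{2+\gamma}t_*$. By induction, for every $j$,
\[
v\le2^{-j}\quad\text{in }\{y>-2^{-j(2+\gamma)}\}\cap\big(B_{r_0^j}\times(t_*,0)\big).
\]
Since $y$ is continuous, this set contains a cylinder $Q_{\varrho_j}$. By continuity, $u(\cdot,0)$ is $2^{-j}$-Lipschitz in $B_{\varrho_j}$. Hence $u(\cdot,0)$ is differentiable at $x=0$, with zero gradient.

\smallskip
\textit{Step 3. (Conclusion)} Suppose that the assertion fails. Then there are a unit vector $e$ and a nonempty open set $O\subset B_1$ such that $y:=e\cdot u-Kt$ satisfies $y(x,t_2)>y(x,t_1)+2$ for $x\in O$. Consider the relatively closed set
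\[
\mathcal R:=\Big\{(x,t)\in O\times(t_1,t_2):\ y(x,t)=\max_{[t_1,t]}y(x,\cdot)\ge y(x,t_1)+2\Big\}.
\]
For almost every $x\in O$, the function $y(x,\cdot)$ is absolutely continuous and maps the section of $\mathcal R$ over $x$ onto a set containing an interval. That section has therefore positive measure, and so $|\mathcal R|>0$. By its definition, $y_t\ge0$ almost everywhere in $\mathcal R$.

On the other hand, let $z\in\mathcal R$. After translating $z$ to the origin, $y-y(z)$ satisfies \eqref{record}. By Step 2, $Du=0$ almost everywhere in $\mathcal R$. There the equation reads $u_t=f$, so $y_t\le1-K<0$. This is a contradiction.
\end{proof}

\begin{remark}
The equation on $\{Du=0\}$ cannot be dropped. For $\kappa>0$, let $u=x_1-\kappa^{-1}e^{\kappa(x_1+\kappa t)}$ where $x_1+\kappa t<0$, and $u=-\kappa t-\kappa^{-1}$ elsewhere. Then $|Du|\le1$ and $u_t=\Delta u$ in $\{Du\neq0\}$, but $Du$ has no modulus of continuity independent of $\kappa$.
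\end{remark}

\section{H\"older continuity of $Du$}

In this section we estimate the oscillation of $Du$ in terms of a bound for $|Du|$.

\begin{theorem}\label{thm:holder}
Under the hypotheses of Theorem~\ref{thm:main}, let $Q^\lambda_R(z_0)\Subset\Omega_T$, and suppose that $|Du|\le\lambda$ and $R|f|\le\lambda^{1+\gamma}$ in $Q^\lambda_R(z_0)$. Then
\[
\osc_{Q^\lambda_r(z_0)}Du\le c\lambda\Big(\frac rR\Big)^\alpha\qquad\text{for }0<r\le R ,
\]
where $\alpha\in(0,1)$ and $c\ge1$ depend only on $n,N,L,\gamma$.
\end{theorem}

We call $u$ a \emph{normalized solution} if it is a strong solution near $\overline{Q_1}$, Assumption~\ref{ass} holds, $|Du|\le1$ in $Q_1$, and $F:=\|f\|_{L^\infty(Q_1)}\le1$. The theorem follows from two propositions, which distinguish whether or not
\begin{equation}\label{alt}
\big|\{|Du|\le1-\sigma\}\cap Q_1\big|\le\sigma|Q_1| .
\end{equation}

\begin{proposition}\label{prop:nondeg}
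There are $\sigma\in(0,\frac12)$, $\beta\in(0,1)$ and $c>0$ such that every normalized solution with $F\le\sigma$ and \eqref{alt} satisfies $[Du]_{\beta;Q_{1/8}}\le c$.
\end{proposition}

\begin{proposition}\label{prop:deg}
For each $\sigma\in(0,\frac12)$ there are $\epsilon_1,\nu\in(0,1)$ and $\rho\in(0,\frac18)$ such that every normalized solution with $F\le\epsilon_1$ for which \eqref{alt} fails satisfies $|Du|\le\nu$ in $Q_\rho$.
\end{proposition}

\subsection{Proof of Proposition~\ref{prop:nondeg}}

We begin with a Caccioppoli type inequality. Its error term is governed by the set
\[
\Sigma:=\{z\in Q_1:\ v(z)<\tfrac14\}.
\]

\begin{lemma}\label{lem:cacc}
Let $u$ be a normalized solution and let $\ell=\ell(x)$ be affine with $|D\ell|\le1$. Set
\[
\omega:=\sup_{Q_{3/4}}|u-\ell|,\qquad\kappa^2:=\int_{Q_{3/4}}(S^2+F^2)\d z,\qquad\mathcal E:=\omega(\kappa^2+|\Sigma|)+\kappa|\Sigma|^{1/2}.
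\]
If $\varphi\in C^1(\overline{Q_{1/2}},\R^N)$ vanishes near the parabolic boundary, then
\begin{equation}\label{lowpart}
\Big|\int_{Q_{1/2}}(1-\chi)\,u_t\cdot\varphi\d z\Big|\le c\|\varphi\|_{C^1}\mathcal E .
\end{equation}
Moreover, for $\rho\le\frac14$ and every matrix $P$ with $\frac38\le|P|\le1$,
\begin{equation}\label{cacc}
\int_{Q_\rho}S^2\d z\le\frac{c}{\rho^2}\int_{Q_{2\rho}}|Du-P|^2\d z+cF^2+c_\rho\,\mathcal E .
\end{equation}
\end{lemma}

\begin{proof}
\textit{Step 1. (The time derivative on $\Sigma$)} The functions $1-\chi$ and $X$ in \eqref{chieq} vanish outside $\Sigma$. By \eqref{chiest},
\[
\|X\|_{L^1(Q_{3/4})}\le c\kappa|\Sigma|^{1/2},\qquad\|g\|_{L^1(Q_{3/4})}\le c\kappa^2 .
\]
Take $\xi\in C^1_c(B_{3/4})$ with $0\le\xi\le1$ and $\xi=1$ in $B_{1/2}$. On $(-\frac9{16},0)$, the function $t\mapsto\int(1-\chi)\xi\d x$ has integral at most $|\Sigma|$. By \eqref{chieq}, its total variation is at most $c(\|X\|_{L^1}+\|g\|_{L^1})$. Hence
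\begin{equation}\label{slice}
\sup_{-1/4<t<0}\int_{B_{1/2}}(1-\chi)\d x\le c(\kappa^2+|\Sigma|).
\end{equation}
Put $y:=u-\ell$, so that $y_t=u_t$ and $|Dy|\le2$. Multiplying \eqref{chieq} by $y\cdot\varphi$ gives
\[
\int(1-\chi)u_t\cdot\varphi\d x=\frac{\mathrm d}{\mathrm dt}\int(1-\chi)\,y\cdot\varphi\d x-\int\Big[(1-\chi)\,y\cdot\varphi_t+X\cdot D(y\cdot\varphi)-g\,y\cdot\varphi\Big]\d x .
\]
Integrate in time, and use \eqref{slice} for the boundary term. Since $\kappa|\Sigma|^{1/2}\le\kappa^2+|\Sigma|$, we obtain \eqref{lowpart}.

\smallskip
\textit{Step 2. (Cancellation in the flux)} Put $Z:=Du-P$ and
\[
\tilde w:=w-\frac{|P|^m}{m}-|P|^{m-2}P_i\cdot Z_i .
\]
By convexity and Taylor's formula, $0\le\tilde w\le c|Z|^2$. From \eqref{id},
\[
\tilde w_t+\cD=\partial_i\big(J_i-|P|^{m-2}P_i\cdot u_t\big).
\]
Writing $Du=P+Z$ in the first two terms of \eqref{flux1}, we decompose
\[
J_i-|P|^{m-2}P_i\cdot u_t=\partial_k\Xi_{ik}+\tilde J_i-|P|^{m-2}(1-\chi)P_i\cdot u_t ,
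\]
where
\[
\begin{aligned}
\Xi_{ik}&:=G_i\cdot P_k-G_k\cdot P_i,\\
\tilde J_i&:=\partial_kG_i\cdot Z_k-Z_i\cdot\partial_kG_k+\big(v^{m-2}u_i-\chi|P|^{m-2}P_i\big)\cdot u_t .
\end{aligned}
\]
The matrix $\Xi$ is antisymmetric, so $\partial_i\partial_k\Xi_{ik}=0$. Furthermore,
\[
\big|v^{m-2}Du-\chi|P|^{m-2}P\big|\le cv^{m-2}|Z| .
\]
Outside $\Sigma$ this holds because $\chi=1$ and $\frac14\le v\le1$. In $\Sigma$ it holds because $|Z|\ge\frac18$ and $\chi\le(8v)^{m-2}$. Hence \eqref{diss} gives $|\tilde J|\le c|Z|(S+F)$.

Let $\eta$ be a smooth cut-off function, equal to $1$ in $Q_\rho$ and vanishing near the parabolic boundary of $Q_{2\rho}$, with $|D\eta|^2+|\eta_t|\le c\rho^{-2}$. By \eqref{test} with $\zeta=\eta^2$, \eqref{diss}, and \eqref{lowpart} with $\varphi=P\,D(\eta^2)$,
\[
\frac12\int S^2\eta^2\d z\le cF^2+\frac c{\rho^2}\int_{Q_{2\rho}}|Z|^2\d z+\frac c\rho\int|Z|(S+F)\eta\d z+c_\rho\,\mathcal E .
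\]
Young's inequality gives \eqref{cacc}.
\end{proof}

The next lemma makes $\omega$ small. In a sequence of solutions, $\bB$ and $f$ may depend on the index.

\begin{lemma}\label{lem:uniform}
Let $u^j$ be normalized solutions with $F_j\to0$. Suppose that $Du^j\to P$ in $L^2(Q_{3/4})$ for a constant matrix with $|P|\ge\frac12$, and that $S_j\to0$ in $L^2$ on compact subsets of $Q_{3/4}$. Then
\[
y^j:=u^j-Px-u^j(0,0)\to0\quad\text{uniformly in }Q_{3/4}.
\]
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:time} and \eqref{scaling} with $\lambda=1$,
\[
|u^j(x,t)-u^j(x,t')|\le2r+\frac{K|t-t'|}{r}\qquad\text{for }x\in B_{3/4},\ r\le\tfrac18 .
\]
Thus $(y^j)$ is equicontinuous on $\overline{Q_{3/4}}$. Let $y$ be a uniform limit of a subsequence. Clearly $Dy=0$ and $y(0,0)=0$. By \eqref{chieq}, with the index omitted from $\chi$, $X$ and $g$,
\[
\partial_t(\chi y^j)=\chi\,\partial_tu^j+\partial_i(X_i\,y^j)-X_i\,\partial_iy^j+g\,y^j .
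\]
By \eqref{chiest}, the right-hand side tends to zero in the sense of distributions. Since $\chi\to1$ in measure, $y_t=0$. Hence $y=0$.
\end{proof}

We measure the distance of $Du$ from a constant by the excess
\[
E(r):=\fint_{Q_r}\big(|Du-(Du)_r|^2+r^2S^2\big)\d z ,
\]
which is invariant under \eqref{scaling} with $\lambda=1$.

\begin{lemma}\label{lem:decay}
There are $\theta\in(0,\frac14)$ and $\epsilon_0\in(0,1)$ with the following property. If $u$ is a normalized solution and, for some $\delta\in(0,\epsilon_0]$,
\[
|(Du)_1|\ge\tfrac12,\qquad E(1)\le\delta^2,\qquad F\le\epsilon_0\delta,
\]
then $E(\theta)\le\delta^2/4$.
\end{lemma}

\begin{proof}
The number $\theta$ is fixed at the end, and the constants $c$ below do not depend on it. If no $\epsilon_0$ works, there is a sequence of normalized solutions with
\[
|(Du)_1|\ge\tfrac12,\qquad E(1)\le\delta^2,\qquad\delta\to0,\qquad F=o(\delta),\qquad E(\theta)>\delta^2/4 .
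\]
We omit the index and pass to subsequences without mention. We may assume that $(Du)_1\to P_\infty$, where $\frac12\le|P_\infty|\le1$.

\smallskip
\textit{Step 1. (Compactness)} In $\Sigma$, both $Du$ and $V$ are at distance at least $\frac14$ from $(Du)_1$. In particular $|\Sigma|\le c\delta^2$. Set
\[
W_\delta:=\frac{V-(Du)_1}{\delta}.
\]
By \eqref{chiest}, $W_\delta$ and $DW_\delta$ are bounded by $c$ in $L^2(Q_1)$. By \eqref{chieq} and Lemma~\ref{lem:simon}, $W_\delta\to W$ in $L^2(Q_1)$, and $DW_\delta\rightharpoonup DW$ weakly. The strong convergence and $|\Sigma|\to0$ imply
\[
\frac{|\Sigma|}{\delta^2}\le16\int_\Sigma|W_\delta|^2\d z\to0 .
\]
Consequently,
\begin{equation}\label{strong}
\frac{Du-(Du)_1}{\delta}\to W\quad\text{in }L^2(Q_1).
\end{equation}
By Lemma~\ref{lem:uniform} we can choose $\ell$ in Lemma~\ref{lem:cacc} so that $\omega\to0$. Since $\kappa\le c\delta$,
\begin{equation}\label{small}
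\mathcal E=o(\delta^2).
\end{equation}

\smallskip
\textit{Step 2. (The limit system)} Apply \eqref{psieq} and \eqref{psiest} with $\psi(v)=\chi(v)v=|V|$. They show that $h_\delta:=(|V|-|(Du)_1|)/\delta$ satisfies the hypotheses of Lemma~\ref{lem:split}: we have $|h_\delta|\le|W_\delta|$, the vector field $b$ is $O(F/\delta)$, and the right-hand side is $O(\delta)$ in $L^1$. Let $Y_\delta$ be given by that lemma.

Almost everywhere outside $\Sigma$ we have $\Delta u=\delta\div W_\delta$ and $Dv=\delta Dh_\delta$. Moreover, $v^\gamma\mathbf 1_{Q_1\setminus\Sigma}$ is bounded by $c$ and converges to $a:=|P_\infty|^\gamma$ in $L^2$. Finally, $\int_\Sigma\chi|u_t|\d z\le c\delta|\Sigma|^{1/2}$. Therefore \eqref{system} gives
\[
\frac{\chi u_t}{\delta}-a\div W_\delta-\Gamma_\delta\to0\quad\text{in }L^1(Q_{1/2}),\qquad\text{where }\ \Gamma_\delta:=\mathbf 1_{Q_1\setminus\Sigma}\,v^\gamma\bB Y_\delta .
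\]
The maps $\Gamma_\delta$ converge weakly in $L^2(Q_{1/2})$ to some $\Gamma$ with
\[
\int_{Q_\rho}|\Gamma|^2\d z\le c\rho^{n+2\alpha_0}\qquad\text{for }\rho\le\tfrac12 .
\]
By \eqref{lowpart} and \eqref{small}, $(1-\chi)u_t/\delta\to0$ in the sense of distributions in $Q_{1/2}$. Hence $u_t/\delta\to a\div W+\Gamma$ in the same sense. By \eqref{strong}, the rows of $W$ are curl free, so $D\div W=\Delta W$. Differentiating in $x$, we obtain
\[
W_t-a\Delta W=D\Gamma\quad\text{in }Q_{1/2}.
\]
Lemma~\ref{lem:heat}, applied to each entry, yields
\begin{equation}\label{Wdecay}
\fint_{Q_{2\theta}}|W-(W)_{2\theta}|^2\d z\le c\,\theta^{2\alpha_0}.
\end{equation}

\smallskip
\textit{Step 3. (Decay of the excess)} Since $(Du)_{2\theta}\to P_\infty$, we may use \eqref{cacc} with $\rho=\theta$ and $P=(Du)_{2\theta}$. Together with \eqref{small}, this gives
\[
E(\theta)\le c\fint_{Q_{2\theta}}|Du-(Du)_{2\theta}|^2\d z+o(\delta^2).
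\]
By \eqref{strong} and \eqref{Wdecay}, $\limsup E(\theta)/\delta^2\le c_1\theta^{2\alpha_0}$ with $c_1=c_1(n,N,L,\gamma)$. If $\theta$ is chosen so that $c_1\theta^{2\alpha_0}<\frac14$, we reach a contradiction.
\end{proof}

It remains to show that \eqref{alt} makes the excess small, up to the top of the cylinder.

\begin{lemma}\label{lem:start}
For each $\epsilon>0$ there is $\sigma\in(0,\frac12)$ such that, if $u$ is a normalized solution with $F\le\sigma$ and \eqref{alt}, then
\[
\int_{Q_{1/4}}\big(|Du-P|^2+S^2\big)\d z\le\epsilon\qquad\text{for some $P$ with }|P|=1 .
\]
\end{lemma}

\begin{proof}
Consider a sequence of such solutions with $\sigma\to0$. It suffices to prove that the integral tends to zero along a subsequence. By \eqref{alt}, $v\to1$ in $L^2(Q_1)$ and $|\Sigma|\to0$. From \eqref{id}, \eqref{test}, \eqref{diss} and Young's inequality,
\begin{equation}\label{Sbound}
\int_{Q_{3/4}}S^2\d z\le c .
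\end{equation}
By \eqref{psieq}--\eqref{sub}, $\psi_0(v)$ is a subsolution of a uniformly parabolic equation whose data are bounded by $cF$. The usual energy estimate for its truncation at the level $k:=\psi_0(1-\sigma)$ gives
\[
\int_{Q_{3/4}\cap\{v>1-\sigma\}}|Dv|^2\d z\le c\int_{Q_{3/4}}\big|D(\psi_0(v)-k)_+\big|^2\d z\le c\big((1-k)^2+F^2\big)\le c\sigma^2 .
\]
We use this and \eqref{flux2} where $v>1-\sigma$, and \eqref{diss}, \eqref{alt} and \eqref{Sbound} elsewhere. It follows that $\|J\|_{L^1(Q_{3/4})}\le c\sqrt\sigma$. For $0\le\zeta\in C^\infty_c(Q_{3/4})$ we deduce that
\[
\int\cD\zeta\d z=\int\Big[\Big(w-\frac1m\Big)\zeta_t-J\cdot D\zeta\Big]\d z\to0 .
\]
Hence $S\to0$ in $L^2$ on compact subsets of $Q_{3/4}$.

By \eqref{chieq}, \eqref{chiest}, \eqref{Sbound} and Lemma~\ref{lem:simon}, a subsequence of $V$ converges in $L^2(Q_{3/4})$. The space and time derivatives of the limit vanish, so it is a constant matrix $P$. As $|\Sigma|\to0$, also $Du\to P$ in $L^2(Q_{3/4})$, and $|P|=1$. By Lemma~\ref{lem:uniform} we may take $\omega\to0$ in Lemma~\ref{lem:cacc}. Since $\kappa\le c$, we have $\mathcal E\to0$. Now \eqref{cacc} with $\rho=\frac14$ shows that $\int_{Q_{1/4}}S^2\d z\to0$.
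\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nondeg}]
Let $\delta_0:=\min\{\epsilon_0,\theta^{n+2}/8\}$, $\delta_k:=2^{-k}\delta_0$ and $r_k:=\theta^k/8$. Fix $z\in Q_{1/8}$, so that $Q_{r_0}(z)\subset Q_{1/4}$. Denote by $E_k$ the excess and by $P^k$ the mean of $Du$ in $Q_{r_k}(z)$. By Lemma~\ref{lem:start} we can choose $\sigma\le\epsilon_0\delta_0$, independent of $z$, such that $E_0\le\delta_0^2$ and $|P^0|\ge\frac34$.

Suppose that $E_i\le\delta_i^2$ for $i\le k$. Then
\[
|P^k-P^0|\le\theta^{-n-2}\sum_{i<k}\delta_i\le\tfrac14 ,
\]
so $|P^k|\ge\frac12$. After rescaling $Q_{r_k}(z)$ to $Q_1$, the source is bounded by $r_k\sigma\le\epsilon_0\delta_k$. Lemma~\ref{lem:decay} gives $E_{k+1}\le\delta_{k+1}^2$. By induction this holds for all $k$ and all $z\in Q_{1/8}$. Campanato's characterization of H\"older spaces gives the assertion, with $\beta$ defined by $\theta^\beta=\frac12$.
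\end{proof}

\subsection{Proof of Proposition~\ref{prop:deg}}

By \eqref{psieq}--\eqref{sub}, the function $h:=1-\psi_0(v)\ge0$ satisfies the hypotheses of Lemma~\ref{lem:DGNM}(ii) with $k=cF$. Take $\rho:=\sigma/(2n+4)$. The complement of $B_{1-\rho}\times(-1+\rho,-\rho)$ in $Q_1$ has measure at most $\frac\sigma2|Q_1|$. Since \eqref{alt} fails,
\[
\frac\sigma2|Q_1|\big(1-\psi_0(1-\sigma)\big)\le c_\rho\Big(\inf_{Q_\rho}h+cF\Big).
\]
If $F\le\epsilon_1$ with $\epsilon_1$ small in terms of $\sigma$, then $h\ge c_\sigma>0$ in $Q_\rho$. As $\psi_0$ is continuous and increasing with $\psi_0(1)=1$, this means that $v\le\nu<1$ in $Q_\rho$. \qed

\subsection{Proof of Theorem~\ref{thm:holder}}

By \eqref{scaling} we may assume that $z_0=0$ and $\lambda=R=1$. Take $\sigma$ and $\beta$ from Proposition~\ref{prop:nondeg}, and then $\epsilon_1,\nu,\rho$ from Proposition~\ref{prop:deg}. Set
\[
\tau:=\rho\,\nu^{1+|\gamma|},\qquad\lambda_j:=\nu^j,\qquad R_j:=\tau^j\min\{\sigma,\epsilon_1\}.
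\]
These choices ensure that
\[
Q^{\lambda_{j+1}}_{R_{j+1}}\subset Q^{\lambda_j}_{\rho R_j}\qquad\text{and}\qquad R_j\lambda_j^{-1-\gamma}\le\min\{\sigma,\epsilon_1\}.
\]
If $|Du|\le\lambda_j$ in $Q^{\lambda_j}_{R_j}$, then rescaling this cylinder produces a normalized solution with $F\le\min\{\sigma,\epsilon_1\}$. If \eqref{alt} fails for it, Proposition~\ref{prop:deg} gives $|Du|\le\lambda_{j+1}$ in the next cylinder. Let $j_0\in\{0,1,\dots,\infty\}$ be the first index at which \eqref{alt} holds. Using Proposition~\ref{prop:nondeg} at that index, we obtain
\[
\osc_{Q^{\lambda_j}_{R_j}}Du\le2\nu^j\quad\text{for }j\le j_0,\qquad\osc_{Q^{\lambda_{j_0}}_{R_j}}Du\le c\,\nu^{j_0}\tau^{\beta(j-j_0)}\quad\text{for }j>j_0 .
\]
In both cases the cylinder contains $Q_{r_j}$, where $r_j:=\nu^{j|\gamma|/2}R_j$. Thus
\[
\osc_{Q_{r_j}}Du\le c\max\{\nu,\tau^\beta\}^j\qquad\text{for all }j .
\]
Since $(r_j)$ is a geometric sequence, the theorem follows. \qed

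\section{Local gradient bounds}\label{sec:lip}

We now remove the dependence on the supremum of $|Du|$.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Theorem~\ref{thm:holder}, $Du$ is locally H\"older continuous. To prove \eqref{mainest}, we may assume that $z_0=0$ and $R=1$. Let $M:=1+\osc_{Q_2}u+\|f\|_{L^\infty(Q_2)}$ and $\gamma_\pm:=\max\{\pm\gamma,0\}$, and define
\[
\lambda(r):=M^{1/(1+\gamma)}+\sup_{Q_r}|Du| .
\]

\textit{Step 1. (Interpolation)} Let $\frac32\le r_1<r_2\le2$ and $z=(x,t)\in Q_{r_1}$. Put $\lambda:=\lambda(r_2)\ge1$ and $\varrho:=(r_2-r_1)\lambda^{-\gamma_-/2}$. Then $Q^\lambda_\varrho(z)\subset Q_{r_2}$, and Theorem~\ref{thm:holder} applies in this cylinder. Hence there is a constant $\vartheta\in(0,1)$ such that the oscillation of $Du$ in $Q^\lambda_{\vartheta\varrho}(z)$ is at most $\lambda/2$. By the divergence theorem and $\gamma_-<1$,
\[
|Du(z)|\le\frac\lambda2+\Big|\fint_{B_{\vartheta\varrho}(x)}Du(\cdot,t)\Big|\le\frac\lambda2+\frac{cM}{\varrho}\le\frac\lambda2+\frac{cM\lambda^{1/2}}{r_2-r_1}.
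\]
Young's inequality gives
\[
\lambda(r_1)\le\tfrac34\lambda(r_2)+\frac{cM^2}{(r_2-r_1)^2}+M^{1/(1+\gamma)} .
\]
Since $\lambda(2)<\infty$, the first term can be absorbed by \cite[Lemma 6.1]{Giu}. We conclude that $\lambda(\frac32)\le cM^{d_0}$, where $d_0:=\max\{2,1/(1+\gamma)\}$.

\smallskip
\textit{Step 2. (H\"older seminorm)} Let now $\lambda:=\lambda(\frac32)$ and $\varrho:=\frac12\lambda^{-\gamma_-/2}$. For $z\in Q_1$ and $r\le\frac12\lambda^{-|\gamma|/2}$,
\[
Q_r(z)\subset Q^\lambda_{r\lambda^{\gamma_+/2}}(z)\subset Q^\lambda_\varrho(z)\subset Q_{3/2}.
\]
Theorem~\ref{thm:holder} gives $\osc_{Q_r(z)}Du\le c\lambda(\lambda^{|\gamma|/2}r)^\alpha$. For points at a larger distance we use $|Du|\le\lambda$. This proves \eqref{mainest} with $d=d_0(1+|\gamma|/2)$.
\end{proof}

\section{Approximating problems}\label{sec:approx}

\subsection{Proof of Theorem~\ref{thm:visc}}

We cannot identify $u$ with the limit of regularized solutions through a uniqueness theorem. Instead we let the approximating equation depend on $u$; for related devices see \cite{Jen,Sil}.

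\smallskip
\textit{Step 1. (The approximating equation)} By scaling, let $Q_{2R}(z_0)=Q_2$. Choose $\varrho\in(0,\frac14)$ such that $\mathcal N:=B_{2+2\varrho}\times(-4-2\varrho,2\varrho)\Subset\Omega_T$. Let $U$ be a bounded, uniformly continuous function on $\R^{n+1}$, $6$-periodic in each space variable, with $U=u$ in $\mathcal N$. Let $\zeta:\R^n\to[0,1]$ be smooth and $6$-periodic, with $\zeta=0$ in $B_2$ and $\zeta=1$ in $[-3,3]^n\setminus B_{2+\varrho}$.

Fix $\delta\in(0,1)$ and a smooth periodic $U_\delta$ with $|U_\delta-U|\le\delta$. Let $\vartheta:\R\to[0,1]$ be smooth, with $\vartheta=0$ on $(-\infty,0]$ and $\vartheta=1$ on $[1,\infty)$. For $\epsilon\in(0,1)$ set
\[
h_\epsilon(r):=\frac{p_++p_--4}{2}\,r+\frac{p_+-p_-}{2}\big(\sqrt{r^2+\epsilon^2}-\epsilon\big).
\]
This function is convex, $h_\epsilon(0)=0$, and $p_--2\le h_\epsilon'\le p_+-2$. As $\epsilon\to0$, it converges uniformly to $\max\{(p_--2)r,(p_+-2)r\}$.

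With a constant $\Lambda>0$ to be chosen, we look for a periodic solution $y=y_\epsilon$ of
\begin{equation}\label{approx}
\begin{cases}
y_t=(\epsilon^2+|Dy|^2)^{\gamma/2}\big[\Delta y+b_1h_\epsilon(\mathcal I)-b_2h_\epsilon(-\mathcal I)\big]+(b_1-b_2)(F+\Lambda\zeta),\\
y(\cdot,-4)=U_\delta(\cdot,-4),
\end{cases}
\end{equation}
where
\[
\mathcal I:=\frac{D^2y\,Dy\cdot Dy}{\epsilon^2+|Dy|^2},\qquad b_1:=\vartheta\Big(\frac{U_\delta-y}{\delta}\Big),\qquad b_2:=\vartheta\Big(\frac{y-U_\delta}{\delta}\Big).
\]
At each point at most one of $b_1,b_2$ is nonzero. Thus the square bracket is uniformly elliptic, and at each point it is convex or concave in $D^2y$. It equals $\Delta y+(p-2)\mathcal I$ for a measurable function $p$ with values in $[p_-,p_+]$. Hence a smooth solution of \eqref{approx} solves \eqref{regularized} with $\mu=\epsilon$ and $|f|\le F+\Lambda\zeta$.

By (E), a smooth solution exists for a short time. The maximum principle bounds $y$ on finite time intervals. Theorem~\ref{thm:main} then bounds $Dy$ in a H\"older space, uniformly up to any finite maximal time, and Lemma~\ref{lem:time} with \eqref{scaling} does the same for $y$. Regarding $y$ and $Dy$ as given coefficients, we get a $C^{2,\beta}$-bound from (K). By (E), the solution exists on $[-4,0]$.

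\smallskip
\textit{Step 2. (Convergence)} We claim that, for a suitable $\Lambda$ and all small $\epsilon$,
\begin{equation}\label{close}
|y_\epsilon-U|\le3\delta+\frac\delta{|t|}\qquad\text{in }\R^n\times[-4,0).
\end{equation}
The problem is symmetric under a change of sign of $y$, $U$ and $U_\delta$, so we only bound $y_\epsilon-U$ from above. Put
\[
\pi(z,z'):=j\big(|x-x'|^q+|t-t'|^2\big).
\]
Fix $j$ so large that $U(z)-U(z')\le\delta+\pi(z,z')$ for all $z,z'$, and that $\pi(z,z')\le\osc U$ implies $|x-x'|<\varrho$ and $|t-t'|<\varrho$. Below, $C$ denotes constants that may depend on $j$ but not on $\epsilon$ or $\Lambda$. The function
\[
\Psi(z,z'):=y_\epsilon(z)-U(z')-\pi(z,z')-\frac{\delta}{|t|},\qquad z\in\R^n\times[-4,0),\quad z'\in\R^{n+1},
\]
attains its maximum at some $(z,z')$. It suffices to show that this maximum is at most $3\delta$. Suppose that it is larger, for a sequence $\epsilon\to0$.

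Comparing with $\Psi(z,z)$ gives $\pi(z,z')\le\osc U$. Moreover, $y_\epsilon(z)-U(z)>2\delta$, hence $y_\epsilon(z)-U_\delta(z)>\delta$. It follows that $t>-4$, and that $b_1=0$ and $b_2=1$ at $z$. Write $a:=2j(t-t')$, $\xi:=Dy_\epsilon(z)$ and $X:=D^2y_\epsilon(z)$. By maximality,
\[
\partial_ty_\epsilon(z)\ge a+\frac\delta{16},\qquad\xi=jq|x-x'|^{q-2}(x-x'),\qquad X\le C|\xi|^{\frac{q-2}{q-1}}I .
\]
In particular $|a|+|\xi|\le C$. Equation \eqref{approx} gives
\begin{equation}\label{atmax}
a+\frac\delta{16}\le\cM^-_\epsilon(\xi,X)-F-\Lambda\zeta(x),
\end{equation}
where
\[
\cM_\epsilon^-(\xi,X):=(\epsilon^2+|\xi|^2)^{\gamma/2}\Big[\tr X-h_\epsilon\Big(-\frac{X\xi\cdot\xi}{\epsilon^2+|\xi|^2}\Big)\Big].
\]
By ellipticity and the upper bound for $X$,
\begin{equation}\label{Mbound}
\cM^-_\epsilon(\xi,X)\le C(\epsilon+|\xi|)^{\kappa},\qquad\kappa:=\gamma+\frac{q-2}{q-1}>0 .
\end{equation}
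We now choose $\Lambda$, independently of $\epsilon$, so large that \eqref{atmax} and \eqref{Mbound} force $\zeta(x)<1$. After a translation by a period, $x\in B_{2+\varrho}$. Therefore $z'\in\mathcal N$, where $U=u\in\cS(F)$. Along a subsequence, $\xi$ converges to some $\xi_0$.

Suppose that $\xi_0\ne0$. Then $X$ is bounded, by its upper bound, \eqref{atmax} and uniform ellipticity. Translating $x$ and $x'$ simultaneously in $\Psi$, we see that
\[
(\bar x,\bar t)\mapsto y_\epsilon(\bar x+x-x',t)-j|t-\bar t|^2
\]
touches $u$ from below at $z'$, up to an additive constant. Hence $a\ge\cM^-(\xi,X)-F$. With \eqref{atmax} this gives
\[
\frac{\delta}{16}\le\cM^-_\epsilon(\xi,X)-\cM^-(\xi,X)\to0,
\]
a contradiction.

Suppose that $\xi_0=0$. The function $-\pi(z,\cdot)$ also touches $u$ from below at $z'$, up to a constant. Using (b) if $x=x'$ and (a) otherwise, we get $a\ge-C|\xi|^\kappa-F$. By \eqref{atmax} and \eqref{Mbound}, $\delta/16\le C(\epsilon+|\xi|)^\kappa\to0$. This contradiction proves \eqref{close}.

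\smallskip
\textit{Step 3. (Passage to the limit)} Letting $\delta\to0$ and choosing $\epsilon\le\delta$ accordingly, we obtain smooth solutions of \eqref{regularized} in $Q_2$ that converge locally uniformly to $u$. Their exponents take values in $[p_-,p_+]$, and their sources are bounded by $F$, because $\zeta=0$ in $B_2$. Apply Theorem~\ref{thm:main} to $(y_\epsilon,\epsilon x_1)$ in cylinders $Q_{2r}(0,t_0)\Subset Q_2$, and pass to the limit by the Arzel\`a--Ascoli theorem. Finally, let $t_0\uparrow0$ and $r\uparrow1$. \qed

\subsection{Proof of Corollary~\ref{cor:exist}}

Replace $p$ and $u_0$ by mollifications. The system \eqref{regularized} is then a smooth quasilinear system with coefficients
\[
v_\mu^\gamma\Big(\delta_{ij}\delta^{ab}+(p-2)\frac{u^a_iu^b_j}{v_\mu^2}\Big),
\]
which satisfy the Legendre condition. By (E) it has a smooth local solution. Apply Lemma~\ref{lem:identity} to $(u,\mu x_1)$ and integrate \eqref{id} over $\mathbb T^n$. For every $m\ge m_0$,
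\[
\frac1m\int_{\mathbb T^n}v_\mu^m(\cdot,t)\d x+\frac12\int_0^t\!\int_{\mathbb T^n}v_\mu^{m-2+\gamma}|D^2u|^2\d z\le\frac1m\int_{\mathbb T^n}v_\mu^m(\cdot,0)\d x .
\]
Letting $m\to\infty$ shows that $|Du|\le\|Du_0\|_{L^\infty}$. Taking $m=m_0$ and using $v_\mu\ge\mu$, we bound $D^2u$, and hence $u_t$, in $L^2$. Theorem~\ref{thm:holder} bounds the H\"older norm of $Du$ away from $t=0$. By (E), the solution is global.

None of these bounds depends on the mollification. Along a subsequence, the gradients converge locally uniformly for $t>0$, the second derivatives and the time derivatives converge weakly in $L^2$, and the exponents converge boundedly almost everywhere. The limit is therefore a strong solution. It takes the initial value $u_0$ because of the $L^2$-bound for $u_t$. \qed

\subsection{Proof of Corollary~\ref{cor:fully}}

The class of equations is invariant under parabolic dilations and under multiplication of $u$ by positive constants. So let $Q_{2R}=Q_2$ and $\osc_{Q_2}u\le1$. Choose smooth functions $H_\epsilon$, vanishing near $0$, with $|H_\epsilon'|\le k$ and $H_\epsilon\to H$ uniformly. The operators $X\mapsto\tr X+H_\epsilon(|X|)$ are smooth and have ellipticity constants $1\pm k$. In the notation of the proof of Theorem~\ref{thm:visc}, we solve
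\[
y_t=\Delta y+H_\epsilon(|D^2y|)+(b_1-b_2)\Lambda\zeta,\qquad y(\cdot,-4)=U_\delta(\cdot,-4).
\]
The maximum principle, applied to this equation and to its first derivatives in $x$, bounds $y$ and $Dy$ on finite time intervals. The map $Dy$ is a strong solution of \eqref{system} with
\[
N=n,\qquad\gamma=0,\qquad\bB=H_\epsilon'(|D^2y|)\,I,\qquad f=D\big[(b_1-b_2)\Lambda\zeta\big].
\]
Here $f$ is bounded and vanishes in $Q_2$, and Assumption~\ref{ass} holds with $L=\max\{\sqrt n,1/(1-k)\}$. Theorem~\ref{thm:main} bounds $D^2y$ in a H\"older space, so $y$ exists on $[-4,0]$ by (E).

The estimate \eqref{close} follows as before, with $q=4$. At a maximum point of $\Psi$ with value larger than $3\delta$ we have $X\le CI$ and
\[
a+\frac{\delta}{16}\le\tr X+H_\epsilon(|X|)-\Lambda\zeta(x).
\]
For large $\Lambda$ this places $z'$ in $\mathcal N$. The translate of $y$ used above is then a test function for $u$, and gives $a\ge\tr X+H(|X|)$. This is impossible once $\sup|H_\epsilon-H|<\delta/16$.

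Thus $u$ is a locally uniform limit in $Q_2$ of smooth solutions of $y_t=\Delta y+H_\epsilon(|D^2y|)$. The interior gradient estimate for uniformly parabolic equations of the form $y_t=\mathcal F(D^2y)$ with $\mathcal F(0)=0$, see \cite{Wan}, bounds $Dy$ in terms of $n$, $k$ and the oscillation of $y$. We apply Theorem~\ref{thm:main} to $Dy$ in cylinders of a fixed size covering $Q_1$ and pass to the limit. This gives the stated estimate. By the equations, the time derivatives converge locally uniformly as well, so $u$ is a classical solution. \qed

\end{document}
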